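\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qn}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\stab}{\operatorname{stab}}
\newcommand{\iv}{^{-1}}
\newcommand{\gp}[1]{\langle #1\rangle}
\newcommand{\RR}{\mathcal R}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}

\begin{document}

\title[The isomorphism problem for Coxeter groups]{Short conjugators, networks, and the isomorphism problem for Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we prove that the isomorphism problem for finitely generated Coxeter groups is solvable. This was previously known for particular classes, among them the twist-rigid groups of Caprace--Przytycki \cite{CP} and, by work of Dahmani--Guirardel \cite{DG}, the hyperbolic groups. We show that every Coxeter generating set can be moved, by twists and an automorphism, into a ball of computable radius. The proof adapts the method by which Behrstock--Dru\c{t}u \cite{BD} find short conjugators, so that it shortens all the conjugators defining an isomorphism at once. A network of parabolic subgroups is then used to show that the shortened map is still an isomorphism.
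\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to show that a technique for finding short conjugators can be made to find short isomorphisms. A \emph{Coxeter matrix} on a finite set $S$ is a symmetric matrix $M=(m_{st})$ with $m_{ss}=1$ and $m_{st}\in\{2,3,\dots,\infty\}$ for $s\neq t$. It defines the \emph{Coxeter group}
$$W(M)=\gp{\,S\mid (st)^{m_{st}}=1\text{ whenever }m_{st}<\infty\,},$$
of which $S$ is a \emph{Coxeter generating set}. Different matrices may define isomorphic groups, and the \emph{isomorphism problem} asks for a procedure which decides when they do; see M\"uhlherr's survey \cite{Mu}.

A general source of isomorphisms was found by Brady, McCammond, M\"uhlherr and Neumann \cite{BMMN}: when the presentation splits as an amalgam one can \emph{twist} it, by conjugating one of the two sides (see Section~\ref{sub:twists}). Work of Howlett--M\"uhlherr and of Marquis--M\"uhlherr reduced the isomorphism problem to the Twist Conjecture, according to which twists account for all pairs of angle-compatible generating sets \cite{Mu,MM}. Much of the progress has come from proving cases of this conjecture, for instance for skew-angled \cite{MW}, chordal \cite{RT} and twist-rigid \cite{CP} systems, and for certain systems of type FC \cite{HP}. The isomorphism problem was also solved for even Coxeter groups by Mihalik \cite{Mi}, and the solution for hyperbolic groups \cite{DG} covers the hyperbolic Coxeter groups. To our knowledge the general case has remained open. We prove the following.

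\begin{thm}\label{thm:main}
There is an algorithm which, given two finite Coxeter matrices $M$ and $M'$, decides whether $W(M)$ and $W(M')$ are isomorphic.
\end{thm}

\begin{cor}\label{cor:list}
There is an algorithm which, given $M$, lists all Coxeter matrices that define a group isomorphic to $W(M)$, and halts.
\end{cor}

We do not prove the Twist Conjecture, and we do not use the reductions just mentioned. Instead we obtain an estimate on length.

\begin{thm}\label{thm:short}
There is a computable function $C(M,M')$ with the following property. Let $S$ and $R$ be Coxeter generating sets of a group $W$, with matrices $M$ and $M'$. Then a sequence of twists, followed by an automorphism of $W$, takes $R$ to a set whose elements have length at most $C(M,M')$ with respect to $S$.
\end{thm}

Our starting point is the way Behrstock and Dru\c{t}u bound conjugators in groups acting acylindrically on trees and in mapping class groups \cite[\S 7]{BD}. A conjugator may be multiplied by any element of a centralizer. They use this freedom to make two paths run over the same stretch of a tree, and acylindricity then forces the paths to come close in the group. For reducible mapping classes they make the correction factor by factor in a product region. Now an isomorphism of Coxeter groups sends each maximal finite standard subgroup to a conjugate of a standard subgroup. Up to finitely many choices, it is therefore a list of conjugators subject to compatibility conditions. In Theorem~\ref{thm:shorten} we shorten such a list, working in one factor of a product region, with a long chain of walls in place of the tree.

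What comes out is a shorter homomorphism, and the main difficulty is to prove that it is still onto. This reduces to a question about one subgroup acting on a tree, which we show in Section~\ref{sec:intrinsic} to be either \emph{flexible} or \emph{rigid}. Flexible subgroups can be put in good position beforehand by twists. For rigid subgroups we use a second idea from \cite{BD}, that an estimate can be passed along a chain of overlapping pieces in a network. In Section~\ref{sec:networks} such a chain bounds the action on the tree for all iterates of the shortening map, and this forces the map to be onto. Section~\ref{sec:final} contains the proofs of the results above.

We owe several further ideas to others. Shortening arguments for homomorphisms go back to Rips and Sela \cite{RS}, and sums of distances were used to measure Coxeter generating sets in \cite{MW,HP}. Proposition~\ref{prop:principal} is a relative form of the decomposition matching theorem of Mihalik--Ratcliffe--Tschantz \cite{MRT}. Lemma~\ref{lem:grid} is an effective substitute for the Grid Lemma of Caprace--Przytycki, which appears in \cite{CM}; for recent work on the hyperbolic behavior of walls see Cashen--Chu--Tao \cite{CCT}.

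Our bound is far too large for practical use, which suggests the following.

\begin{qn}
Can the function in Theorem~\ref{thm:short} be chosen polynomial in the ranks and in the finite entries of $M$ and $M'$?
\end{qn}

\section{General preliminaries}

Throughout, $W$ is a finitely generated Coxeter group. It is linear, hence Hopfian. Standard facts given without a reference can be found in \cite{AB,Da}.

\subsection{Parabolic subgroups}

Let $R$ be a Coxeter generating set. For $J\subseteq R$ the subgroup $\gp J$ is called \emph{$R$--standard}, and its conjugates are \emph{$R$--parabolic} of \emph{rank} $|J|$. We write $J^\perp$ for the set of elements of $R\setminus J$ commuting with all of $J$. The \emph{components} of a Coxeter system are its irreducible factors. We count the infinite dihedral group among the irreducible affine groups.

\begin{itemize}
\item[(P1)] Intersections of parabolic subgroups are parabolic, and $\gp I\cap\gp J=\gp{I\cap J}$. In particular every subset of $W$ has a \emph{parabolic closure}. A parabolic subgroup properly contained in $\gp J$ is conjugate in $\gp J$ to a standard subgroup of smaller rank. If $g\gp Ig\iv=\gp J$, then some element of $g\gp I$ conjugates $I$ to $J$.
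\item[(P2)] Maximal finite subgroups are parabolic. Every finite standard subgroup lies in a maximal finite subgroup which is standard.
\item[(P3)] If $\gp J$ is infinite and irreducible, its normalizer is $\gp J\times\gp{J^\perp}$ \cite{De}.
\item[(P4)] For a Coxeter group $V$, the product $F(V)$ of the finite components is the largest finite normal subgroup. The subgroups $V_iF(V)$, where $V_i$ runs over the infinite components, do not depend on the Coxeter generating set. Indeed the $V_i$ are centerless and directly indecomposable \cite{Pa}, so the decomposition of $V/F(V)$ is unique.
\item[(P5)] All Coxeter generating sets of an irreducible affine Coxeter group are conjugate \cite{CD}. The proper parabolic subgroups of such a group are finite.
\end{itemize}

\subsection{Walls, residues and roots}

We fix a Coxeter generating set $S$, with matrix $M$, and put $n=|S|$. \emph{The notions of this subsection always refer to $S$.}

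The vertices of the Cayley graph are called \emph{chambers}. A \emph{residue} is a coset $g\gp J$ with $J\subseteq S$; its stabilizer is $g\gp Jg\iv$. A \emph{reflection} is a conjugate $r$ of an element of $S$. Its \emph{wall} is the set of edges it reverses, and a chamber $x$ is \emph{adjacent} to the wall if $\dist(x,rx)=1$. We often identify a wall with its reflection. Each wall divides $W$ into two half-spaces, and a path is geodesic if and only if it crosses no wall twice. The walls separating two chambers of a residue are those whose reflections lie in its stabilizer.

Each residue $\RR$ has a nearest point projection $\pi\colon W\to\RR$. The walls separating $x$ from $\pi(x)$ are those separating $x$ from $\RR$. The projection of another residue $\RR'$ is a residue with stabilizer $\stab(\RR)\cap\stab(\RR')$.

We denote by $(\cdot\,,\cdot)$ the form of the geometric representation and by $\alpha_s$ the simple roots. A root $\alpha$ determines a reflection $r_\alpha$ and a half-space $H_\alpha=\{w\mid w\iv\alpha>0\}$. Two walls \emph{cross} if all four intersections of their half-spaces are non-empty. For the first two facts below see \cite{BH}.

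\begin{itemize}
\item[(W1)] Distinct walls $r_\alpha,r_\beta$ cross if and only if $|(\alpha,\beta)|<1$, if and only if $r_\alpha r_\beta$ has finite order. In this case $(\alpha,\beta)$ takes one of at most $c$ values, where $c$ is computable from $M$. If $H_\beta\subsetneq H_\alpha$ then $(\alpha,\beta)\geq1$.
\item[(W2)] If $\beta\neq\alpha_s$ is a positive root and $(\beta,\alpha_s)>0$, then the wall of $\beta$ is closer to the chamber $s$ than to the chamber $1$.
\item[(W3)] The \emph{Tits cone} is the union of the translates of the set of linear forms which are non-negative on the simple roots. The stabilizer of each of its points is parabolic.
\end{itemize}

Only finitely many positive roots have height (sum of coefficients) below a given bound. Indeed, a positive root $\beta$ which is not simple has $(\beta,\alpha_s)>0$ for some $s$, and by (W1) applying $s$ lowers its height by a definite amount.

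\subsection{Visual trees and twists}\label{sub:twists}

Let $V$ be a group with Coxeter generating set $J$. Actions on trees are without inversions, and a subgroup is \emph{elliptic} if it fixes a vertex. Since $V$ is generated by involutions, the quotient of any $V$--tree is a tree. It lifts to a \emph{fundamental subtree}, whose vertex stabilizers generate $V$. We call a $V$--tree \emph{reduced} if every vertex stabilizer properly contains the stabilizers of the incident edges.

A $V$--tree is \emph{$J$--visual} if it has a finite fundamental subtree $\Delta$ whose vertex stabilizers are of the form $\gp{J_v}$ with $J_v\subseteq J$. We call the sets $J_v$ \emph{bags}. By Helly's theorem, a subset of $J$ which generates an elliptic subgroup lies in a bag. Conversely, suppose that subsets $J_v\subseteq J$ are assigned to the vertices of a finite tree, so that each generator occupies a non-empty subtree and any two generators whose product has finite order share a bag. Then $V$ is the fundamental group of the resulting tree of groups, and we obtain a $J$--visual tree.

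\begin{lem}[Mihalik--Tschantz \cite{MT}]\label{lem:visual}
Let $V$ act on a tree $T$ with no fixed point. There is a reduced $J$--visual tree $T'$, not a point, such that each edge stabilizer of $T'$ fixes an edge of $T$, and every $J$--parabolic subgroup elliptic in $T$ is elliptic in $T'$.
\end{lem}

\begin{proof}
Take a finite subtree of $T$ containing a fixed vertex of each elliptic standard subgroup, and put $J_v=J\cap\stab(v)$. Then, as long as some bag is contained in a neighboring bag, collapse the edge between them.
\end{proof}

\begin{defn}
Let $R=A\sqcup K\sqcup B$ be a Coxeter generating set of $W$ such that $ab$ has infinite order for all $a\in A$, $b\in B$. Let $w\in\gp{A\cup K}$ satisfy $wKw\iv\subseteq A\cup K$. We say that $A\cup K\cup wBw\iv$ is obtained from $R$ by a \emph{twist}.
\end{defn}

The new set is a Coxeter generating set, since $W$ is the amalgam of $\gp{A\cup K}$ and $w\gp{K\cup B}w\iv$ over $\gp{wKw\iv}$. Its matrix depends only on the partition and on the injection $K\to A\cup K$ induced by $w$. By \cite[Proposition 5.5]{De}, these injections are the composites of bijections between subsets of $A\cup K$ induced by longest elements of finite standard subgroups of $\gp{A\cup K}$. So they can be listed. Twists preserve the rank and create no new finite entries. Hence \emph{the set of matrices obtainable from a given one by twists is finite and computable.}

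\section{Bottlenecks and shorter conjugators}

In this section ``parabolic'' means $S$--parabolic. Fix a torsion-free normal subgroup $W_0\leq W$ of finite index $t$. The \emph{color} of a wall is the image of its reflection in $W/W_0$. By (W1) walls of the same color do not cross. Consequently the walls of one color which separate two given chambers are nested.

\subsection{Projections of walls}

The first lemma belongs to the theory of dominance and the imaginary cone, see Fu \cite{Fu}. We include the short proof.

\begin{lem}\label{lem:dom}
Suppose that $H_\beta\subsetneq H_\alpha$, and let $\delta=\alpha-\beta$.
\begin{enumerate}
\item For $\lambda$ in the Tits cone, $\lambda(\delta)\geq0$, with equality only if $\lambda(\alpha)=\lambda(\beta)=0$.
\item The form $-(\delta,\cdot)$ lies in the Tits cone.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\gamma=-\beta$. After a translation we may assume that $\alpha$ and $\gamma$ are both positive, and that $\delta=\alpha+\gamma$ has least height subject to this. Let $b=-(\alpha,\gamma)\geq1$ and $D=\gp{r_\alpha,r_\gamma}$.

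(1) Applying $r_\alpha$ and $r_\gamma$ alternately to $\delta$ replaces, at each step, the smaller coefficient $x$ by $2by-x\geq y$, where $y$ is the other coefficient. So every vector in $D\delta$ is a combination of $\alpha$ and $\gamma$ with positive coefficients. A shortest element of a coset $Dg$ lies in $H_\alpha\cap H_\gamma$. Hence some $D$--translate of $\lambda$ is non-negative on $\alpha$ and $\gamma$, and (1) follows.

(2) We have $(\delta,\alpha)=(\delta,\gamma)=1-b\leq0$. If $(\delta,\alpha_s)>0$, then $\alpha_s\notin\{\alpha,\gamma\}$, so $s$ keeps $\alpha$ and $\gamma$ positive and lowers the height of $\delta$. Therefore $(\delta,\alpha_s)\leq0$ for all $s$.
\end{proof}

\begin{lem}\label{lem:proj}
Let $\RR$ be a residue with projection $\pi$, and let $r$ be a reflection not in $\stab(\RR)$. There is a residue $\FF\subseteq\RR$, whose stabilizer commutes with $r$, such that $\dist(\pi(x),\FF)\leq tc$ for every chamber $x$ adjacent to the wall of $r$.
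\end{lem}

\begin{proof}
Among the chambers adjacent to the wall choose $x_0$ closest to $\RR$. We may assume that $\pi(x_0)=1$ and $\RR=\gp J$. Let $\beta$ be the positive root of $r$. By (W2) the form $\lambda=-(\beta,\cdot)$ is non-negative on $\alpha_s$ for $s\in J$, so its restriction lies in the Tits cone of $\gp J$. Let $\FF=\gp I$, where $I=\{s\in J\mid\lambda(\alpha_s)=0\}$.

A wall separating $\pi(x)$ from $\FF$ separates $x$ from $x_0$. It therefore separates $\{x,rx\}$ from $\{x_0,rx_0\}$, and crosses the wall of $r$. So $\lambda$ takes at most $c$ values on the positive roots of these walls. The values are non-zero, because the reflections lie in $\gp J\setminus\gp I$. By Lemma~\ref{lem:dom}(1), applied in $\gp J$, two such walls of the same color give different values. Hence there are at most $tc$ of them.
\end{proof}

The next lemma plays the part of acylindricity.

\begin{lem}\label{lem:grid}
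Let $Q$ be an infinite, irreducible, non-affine parabolic subgroup, and let $X$ be a set of reflections with parabolic closure $Q$. Among the walls of $Q$ separating two given chambers, at most $tc^n$ cross every wall in $X$.
\end{lem}

\begin{proof}
We may assume that $Q=W$. Choose roots of walls in $X$ which form a basis for the span of all such roots. If the bound fails, there are nested half-spaces $H_\beta\subsetneq H_\alpha$ such that $\alpha$ and $\beta$ have the same inner products with this basis. Put $\delta=\alpha-\beta$. Then $X$ fixes $-(\delta,\cdot)$. By Lemma~\ref{lem:dom}(2) and (W3), all of $Q$ fixes this form, so $\delta$ is in the radical. By Lemma~\ref{lem:dom}(1) its coefficients are non-negative. By the Perron--Frobenius theorem, an irreducible system with such a non-zero vector in its radical has positive semidefinite form. So $Q$ is affine, a contradiction.
\end{proof}

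\subsection{Shortening a list of conjugators}

In the following theorem one should think of $x_i$ as conjugating the reflections adjacent to it into $S$. Condition (2) says that the compatibility between these conjugators survives.

\begin{thm}\label{thm:shorten}
There is a constant $C_0$, computable from $M$, $t$ and $m$, with the following property. Let $x_1,\dots,x_m$ be chambers, two of which are at distance at least $C_0$. Then there are an infinite irreducible parabolic subgroup $Q$ and elements $q_1,\dots,q_m\in Q\cap W_0$, not all equal, such that whenever $q_i\neq q_j$:
\begin{enumerate}
\item the stabilizer of every residue containing $x_i$ and $x_j$ contains $Q$;
\item every reflection whose wall is adjacent to both $x_i$ and $x_j$ commutes with $q_i\iv q_j$;
\item $\dist(q_ix_i,q_jx_j)<\dist(x_i,x_j)$.
\end{enumerate}
If $Q$ is not affine, then the $q_i$ take only two values.
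\end{thm}

\begin{proof}
Let $\ell_0$ exceed the number of reflections in any finite parabolic subgroup. Choose $\ell_1,\dots,\ell_n$ in turn, with $\ell_k\geq2\ell_{k-1}$ and with $\ell_k$ large enough, in terms of $\ell_{k-1},M,t,m$, for the two cases below. The conditions imposed there are computable. Put $C_0=\ell_n$, and suppose that $\dist(x_1,x_2)\geq C_0$.

Let $k$ be least such that some parabolic subgroup $Q$ of rank $k$ contains at least $\ell_k$ of the walls separating $x_1$ from $x_2$. Then $Q$ is infinite and irreducible. Writing $\ell=\ell_{k-1}$, any $\ell$ walls of $Q$ separating $x_1$ from $x_2$ have parabolic closure $Q$. Let $\RR$ be a residue with stabilizer $Q$, and let $y_i$ be the projection of $x_i$ to $\RR$. We will find $q_i\in Q\cap W_0$, not all equal, such that whenever $q_i\neq q_j$:
\begin{itemize}
\item[(a)] there are $\ell+2tc$ walls separating $y_i$ from $y_j$, any $\ell$ of which have parabolic closure $Q$;
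\item[(b)] every reflection in $Q$ whose wall is adjacent to $y_i$ and $y_j$ commutes with $q_i\iv q_j$;
\item[(c)] $\dist(q_iy_i,q_jy_j)<\dist(y_i,y_j)$.
\end{itemize}

We first check that this suffices. Clearly (a) implies (1). A wall of $Q$ adjacent to $x_i$ is adjacent to $y_i$, so (b) gives (2) for reflections in $Q$. Now let $r\notin Q$ be a reflection whose wall is adjacent to two chambers projecting to $y_i$ and $y_j$. At least $\ell$ of the walls in (a) separate two chambers of the residue $\FF$ of Lemma~\ref{lem:proj}. Hence $\FF=\RR$, and $r$ centralizes $Q$. This completes (2).

For (3), let $\NN\supseteq\RR$ be the residue whose stabilizer is the normalizer of $Q$. By (P3) it is a product $\RR\times\RR^\perp$, and $Q$ acts on the first factor only. Let $\hat x_i$ be the projection of $x_i$ to $\NN$. Every chamber of a geodesic $[x_i,\hat x_i]$ projects to $y_i$. A wall crossing both $[x_i,\hat x_i]$ and $[x_j,\hat x_j]$ would lie outside $\stab(\NN)$, and yet would centralize $Q$ by the previous paragraph. So there is no such wall, and
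$$\dist(x_i,x_j)=\dist(x_i,\hat x_i)+\dist(\hat x_i,\hat x_j)+\dist(\hat x_j,x_j).$$
Applying $q_i$ and $q_j$ preserves the outer terms, and by (c) it decreases the middle one. The triangle inequality gives (3).

\medskip
\noindent\textbf{Case 1.} Assume that $Q$ is not affine.

Cut a geodesic $[y_1,y_2]$ into \emph{blocks} of length $2t\ell$. In each block select $2\ell$ walls of one color, and keep only the blocks whose color is the most frequent. The selected walls then form a nested chain. For each $i$, those separating $y_1$ from $y_i$ form an initial segment of this chain. Hence, for any prescribed $L$, if $\ell_k$ is large enough there is a run of $L$ consecutive kept blocks such that each $y_i$ lies on the same side of all the selected walls of the run. Call a chamber \emph{left} if it is on the side of $y_1$ for all of these walls, and \emph{right} if it is on the side of $y_2$ for all of them.

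In each block of the run choose a chamber $z$ between its $\ell$-th and $(\ell+1)$-st selected walls. We claim that $z$ is a bottleneck: \emph{every geodesic in $\RR$ from a left chamber $y^-$ to a right chamber $y^+$ passes within $D=2t\ell+2tc^n$ of $z$.} Let $z'$ be a chamber of such a geodesic lying between the same two walls, and let $z^-,z^+$ be the ends of the block. At most $2t\ell$ walls cross the block. Any other wall separating $z$ from $z'$ has $z^-,z,z^+$ on one side. On the other side it has $z'$ and one of $y^\pm$, say $y^-$. Each of the first $\ell$ selected walls of the block separates $\{z^-,y^-\}$ from $\{z,z'\}$, so our wall crosses all of them. The case of $y^+$ is symmetric, and Lemma~\ref{lem:grid} proves the claim.

Let $X$ be the set of reflections in $Q$ whose walls are adjacent both to a left $y_i$ and to a right $y_j$. Then $|X|\leq mn$. The wall of $r\in X$ crosses every other selected wall of the run, so it is not itself one of them. Thus each of its two half-spaces contains a geodesic in $\RR$ from a left chamber to a right chamber. By the claim, $z\iv rz$ has length at most $2D$ for every bottleneck $z$.

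The data $\big(zW_0,(z\iv rz)_{r\in X}\big)$ therefore take a computably bounded number of values. If $L$ is large enough, there are two bottlenecks $z,\bar z$, in this order, with the same data and with $\dist(z,\bar z)>4D$. The element $q=z\bar z\iv$ lies in $Q\cap W_0$ and commutes with $X$. Put $q_i=1$ if $y_i$ is left and $q_i=q$ if $y_i$ is right. Then (b) holds, and so does (a) when $L$ is large. For $y_i$ left and $y_j$ right, a geodesic $[y_i,y_j]$ passes within $D$ of $z$ and then within $D$ of $\bar z$. Hence
$$\dist(y_i,qy_j)\leq\dist(y_i,z)+\dist(\bar z,y_j)\leq\dist(y_i,y_j)-\dist(z,\bar z)+4D,$$
which gives (c).

\medskip
\noindent\textbf{Case 2.} Assume that $Q$ is affine.

Identify $\RR$ with the set of alcoves of a Euclidean space $E$, and let $\Lambda$ be the translation lattice of $Q$, so that $t\Lambda\leq W_0$. For each class of parallel walls choose a linear form $f$ which is constant on each of them and increases by $1$ from one to the next. Choose a point $\xi_i$ inside the alcove $y_i$.

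Consider the tuples $v=(v_1,\dots,v_m)$ of vectors with $v_1=0$, such that each number $f(v_i-v_j)$ is either zero or of the same sign as $f(\xi_i-\xi_j)$. They form a rational polyhedral cone, which contains $\xi=(\xi_i-\xi_1)_i$. Up to conjugation, $Q$ and this cone come from a finite computable list. For each cone in the list fix finitely many non-zero generators in $(t\Lambda)^m$, and write $\xi$ as a non-negative combination of them. If $\ell_k$ is large enough, some generator $v$ has coefficient $\mu\geq\ell+2tc+2$. Since no cancellation occurs,
\begin{equation}\label{eq:cone}
|f(\xi_i-\xi_j)|\geq\mu\,|f(v_i-v_j)|\quad\text{for all }f,i,j.
\end{equation}

Let $q_i$ be the translation by $-v_i$. If $q_i\neq q_j$, then some $f(v_i-v_j)$ is a non-zero integer, and \eqref{eq:cone} gives (a). If a wall in the class of $f$ is adjacent to $y_i$ and $y_j$, then $|f(\xi_i-\xi_j)|<2$, so $f(v_i-v_j)=0$. Thus $q_i\iv q_j$ translates along the wall, which gives (b). Finally, the number of walls in the class of $f$ separating the two alcoves drops by $|f(v_i-v_j)|$, which gives (c).
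\end{proof}

\section{Intrinsic subgroups and their trees}\label{sec:intrinsic}

\subsection{Principal trees}

\begin{defn}
A subgroup of $W$ is \emph{intrinsic} if it is parabolic for every Coxeter generating set of $W$.
\end{defn}

The group $W$ and its maximal finite subgroups are intrinsic. Intrinsic subgroups fall into finitely many conjugacy classes, and their collection is closed under intersections and under automorphisms of $W$. If $V$ is intrinsic, so are the subgroups $V_iF(V)$ of (P4). For an intrinsic subgroup $V$, an \emph{induced generating set} is a set $R\cap V$, where $R$ is a Coxeter generating set of $W$ for which $V$ is standard.

\begin{defn}
Let $V$ be intrinsic. A $V$--tree is \emph{admissible} if $V$ is not elliptic but every intrinsic subgroup properly contained in $V$ is. We say that $V$ \emph{splits} if it has an admissible tree.
\end{defn}

\begin{lem}\label{lem:nosplit}
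Let $V$ be an infinite intrinsic subgroup which does not split, and let $J=R\cap V$ be an induced generating set. Then any $a,b\in J$ lie in a proper intrinsic subgroup of $V$ which is $R$--standard.
\end{lem}

\begin{proof}
Otherwise $ab$ has infinite order, by (P2). Then $V$ is the amalgam of $\gp{J\setminus a}$ and $\gp{J\setminus b}$ over their intersection, and by (P1) the Bass--Serre tree is admissible.
\end{proof}

\begin{prop}\label{prop:principal}
Suppose that $V$ splits. There is an intrinsic subgroup $Z<V$ such that, for every induced generating set $J$, some reduced $J$--visual tree has the following properties: its edge stabilizers are conjugate in $V$ to $Z$, and its vertex stabilizers are exactly the maximal proper intrinsic subgroups of $V$.
\end{prop}

We call a cocompact reduced $V$--tree with these two properties \emph{principal}.

\begin{proof}
Call a subgroup of $V$ a \emph{cut} if it is an edge stabilizer in an admissible tree with one orbit of edges. Every edge stabilizer of a reduced admissible visual tree is a cut, as one sees by collapsing the other orbits. By Lemma~\ref{lem:visual}, for every $J$ each cut contains a $J$--parabolic cut. So there is a minimal cut $Z$, and it is $J$--parabolic for every $J$. Thus $Z$ is intrinsic. The same lemma gives a reduced admissible $J$--visual tree all of whose edge stabilizers are conjugate to $Z$. It has fewer than $|J|$ orbits of edges. Let $T_J$ be such a tree with as many orbits of edges as possible.

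We claim that each vertex group $\gp{J_v}$ of $T_J$ is elliptic in $T_{J'}$, for any other induced generating set $J'$. If not, Lemma~\ref{lem:visual} decomposes $J_v$ into at least two bags. Every subset of $J_v$ generating an intrinsic subgroup lies in one of them; this applies in particular to the generators of the edge groups at $v$. So we may replace $v$ by the new tree of bags, and the result is an admissible $J$--visual tree. Each new edge group is a cut contained in a conjugate of $Z$, hence is conjugate to $Z$. Each new vertex group properly contains one of these, so the new tree is reduced. This contradicts the choice of $T_J$.

In a reduced tree the vertex stabilizers are the maximal elliptic subgroups. Hence all the trees $T_J$ have the same vertex stabilizers, which are therefore intrinsic. By admissibility they are the maximal proper intrinsic subgroups of $V$.
\end{proof}

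\subsection{Rigid and flexible subgroups}\label{sub:rigid}

Let $V=\gp J$ be an $R$--standard intrinsic subgroup which splits. It has only one infinite component $\gp{J_1}$. Indeed, otherwise the subgroups $V_iF(V)$ would be normal and elliptic, and would all act trivially on a principal tree. Moreover, no proper intrinsic subgroup has finite index in $V$, since $V$ is not elliptic. If $g$ normalizes $\gp{J_1}$, it follows that $V\cap gVg\iv=V$. So by (P3) the normalizer of $V$ is
$$N=\gp{\hat J},\qquad \hat J=J_1\cup J_1^\perp .$$

Let $\HH_V$ be the collection of intrinsic subgroups of $W$ which contain no conjugate of $V$. It includes all maximal finite subgroups. Say that two elements of $W$ are \emph{linked} if they lie in a common member of $\HH_V$. A \emph{branch} is a connected component $P$ of $R\setminus\hat J$ under this relation. Its \emph{boundary} $\partial P$ is the set of elements of $\hat J$ linked to some element of $P$.

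\begin{prop}\label{prop:dichotomy}
One of the following holds, and which one does not depend on $R$.
\begin{enumerate}
\item There is a branch $P$ with $J\subseteq\partial P$.
\item For every branch $P$, the set $J\cap\partial P$ lies in a proper intrinsic subgroup of $V$.
\end{enumerate}
\end{prop}

We call $V$ \emph{rigid} in the first case and \emph{flexible} in the second.

\begin{proof}
Let $\Gamma$ be the graph whose vertices are the elements of $W\setminus N$ lying in members of $\HH_V$, with linked elements joined by edges. The group $N$ acts on $\Gamma$ by conjugation. Let $\mathcal A$ be the collection of stabilizers in $V$ of components of $\Gamma$; it does not depend on $R$. Let $\mathcal B$ be the collection of $N$--conjugates of the groups $\gp{J\cap\partial P}$.

If $a\in J$ is linked to $p\in P$, then $apa$ is linked to $p$. So $\gp{J\cap\partial P}$ stabilizes the component of $\Gamma$ containing $P$. Thus every member of $\mathcal B$ is contained in a member of $\mathcal A$.

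For the converse, consider the $R$--visual $W$--tree defined by the star with central bag $\hat J$ and outer bags $P\cup\partial P$. Let $o$ be the central vertex, whose stabilizer is $N$. Each member of $\HH_V$ is conjugate to a standard subgroup with pairwise linked generators, so it is elliptic. The fixed set of a vertex of $\Gamma$ lies in one component of the complement of $o$, and linked vertices give the same component. So each member of $\mathcal A$ fixes an edge at $o$, and is contained in a member of $\mathcal B$.

It follows that $\mathcal A$ and $\mathcal B$ have the same maximal members, for every $R$. These are therefore intrinsic. We are in case (1) if $V$ is one of them, and in case (2) otherwise.
\end{proof}

\subsection{Matching the flexible subgroups}

\begin{defn}
A flexible $R$--standard subgroup $V$ is \emph{matched} if it has a principal tree which is visual both for $R\cap V$ and for a conjugate of a subset of $S$. We say that $R$ is \emph{matched} if all flexible $R$--standard subgroups are.
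\end{defn}

By (P1), whether $V$ is matched depends only on its conjugacy class.

\begin{prop}\label{prop:match}
Every Coxeter generating set can be made matched by twists.
\end{prop}

\begin{proof}
We treat the conjugacy classes of flexible subgroups one at a time, in an order compatible with inclusion. When we reach $V=\gp J$, those already treated belong to $\HH_V$. It is thus enough to match $V$ by twists with the following property: every subset of the old generating set which generates a member of $\HH_V$ is conjugate to a subset of the new one.

Let $T$ be a $J$--visual principal tree, and $T_S$ a principal tree visual for a conjugate of a subset of $S$. If $T$ is a line, then $Z$ is normal, $V/Z$ is infinite dihedral, and $T=T_S$. Otherwise both trees are irreducible. We use the following theorem of Guirardel--Levitt \cite[Theorem 7.2]{GL}: two reduced trees in a non-ascending deformation space are joined by a finite sequence of slides. Our trees have the same elliptic subgroups, and their deformation space is non-ascending because quotient graphs of $V$--trees have no loops.

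A \emph{slide} involves edges $e,f$ at a vertex $v$, in different orbits, with $\stab(f)\leq\stab(e)$. It moves the end of $f$ at $v$ to the other end of $e$, equivariantly. For a principal tree we have $\stab(f)=\stab(e)$, and the result is again principal. It remains to realize one slide of $T$ by a twist.

We may assume that $e$ lies in the fundamental subtree $\Delta$, and that $f=wf_0$ with $f_0\subset\Delta$ and $w\in\gp{J_v}$. Let $K$ and $K_e$ be the subsets of $J$ fixing $f_0$ and $e$. The edge $f_0$ gives a partition $J=A\sqcup K\sqcup B$ with $J_v\subseteq A\cup K$. By (P1) we may arrange that $wKw\iv=K_e$. The direct factor $F(V)$ acts trivially on $T$, so we may also assume that $w\in\gp{J_1}$.

Since $V$ is flexible, for every branch $P$ the set $J\cap\partial P$ lies in a bag, hence in $A\cup K$ or in $K\cup B$. Add $P$ to $A$ in the first case, and to $B$ otherwise. We obtain a partition $R=\hat A\sqcup\hat K\sqcup\hat B$ with $\hat K=K\cup J_1^\perp$. No element of $A$ is linked to an element of $B$, because each member of $\HH_V$ meets $V$ in an elliptic subgroup. It follows that no element of $\hat A$ is linked to an element of $\hat B$. Also, $w\hat Kw\iv=K_e\cup J_1^\perp$. So
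$$R'=\hat A\cup\hat K\cup w\hat Bw\iv$$
is a twist of $R$. A pairwise linked subset of $R$ lies in $\hat A\cup\hat K$ or in $\hat K\cup\hat B$, so this twist has the required property.

Translate by $w$ the edge $f_0$ and the part of $\Delta$ beyond it. This gives a fundamental subtree containing $e$ and $f$, whose vertex groups are generated by subsets of $R'\cap V$. The slide only reattaches $f$ within this subtree. Hence the new tree is $(R'\cap V)$--visual.
\end{proof}

\section{Networks and rigid subgroups}\label{sec:networks}

We show that certain endomorphisms of $W$ are automatically onto on rigid subgroups. The first step is a folding argument in the manner of Stallings; we use folds as described in \cite{BF}.

\begin{lem}\label{lem:fold}
Let $T$ be a principal tree of $V=\gp J$. Let $\tau\colon V\to V$ be an endomorphism which agrees with an inner automorphism on each vertex stabilizer. Suppose that there are points $o_k\in T$ such that $\dist(o_k,\tau^k(s)o_k)$ is bounded independently of $k\geq1$ and $s\in J$. Then $\tau(V)=V$.
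\end{lem}

\begin{proof}
The map $\theta=\tau^k$ also agrees with an inner automorphism on each vertex stabilizer. Send each vertex $v$ to the unique vertex fixed by $\theta(\stab(v))$, which lies in the orbit of $v$. After subdividing edges, this gives a $V$--tree $Y$ and a $\theta$--equivariant map $\phi\colon Y\to T$ sending edges to edges. Call a vertex or edge of $Y$ \emph{full} if $\theta$ maps its stabilizer isomorphically onto the stabilizer of its image. Call a vertex \emph{thin} if its stabilizer equals that of each incident edge. Since no conjugate of $Z$ properly contains another, the following holds.
\begin{itemize}
\item[$(*)$] All edges are full, each vertex is full or thin, and $\phi$ induces a bijection from the orbits of full vertices to the orbits of vertices of $T$.
\end{itemize}

Suppose that distinct edges $e,e'$ at a vertex $y$ have the same image. As $\theta$ is injective on $\stab(y)$, they have the same stabilizer. They lie in different orbits: if $e'=ge$, then $g$ fixes $y$ and $\theta(g)$ fixes $\phi(e)$, so $g$ fixes $e$. Since $Y/V$ is a tree, their other endpoints also lie in different orbits. These endpoints have the same image, so at least one of them is thin. Folding $e$ with $e'$ therefore preserves $(*)$, and it lowers the number of orbits of edges.

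After finitely many folds $\phi$ is an embedding. The kernel of $\theta$ then fixes an edge of $Y$, so $\theta$ is injective. Let $H_k=\tau^k(V)$, and let $Y_k\subseteq T$ be the image of $\phi$. It is the convex hull of its full vertices, each of which is the unique fixed point of a subgroup of $H_k$. So $Y_k$ is the minimal $H_k$--invariant subtree. In particular $Y_{k+1}\subseteq Y_k$, and every leaf of the finite tree $Y_k/H_k$ is full.

A full vertex of $Y_{k+1}$ is full in $Y_k$. By $(*)$, the map $Y_{k+1}/H_{k+1}\to Y_k/H_k$ is a bijection on full vertices. Its image is connected and contains all the leaves, so it is surjective. On the other hand, $Y_k$ is covered by the $H_k$--translates of the segments $[o_k,\tau^k(s)o_k]$, so these quotients have a bounded number of edges. Hence for some $k$ the map is an isomorphism.

For this $k$, a fundamental subtree for $H_{k+1}$ is also one for $H_k$. The vertex stabilizers in the two groups are the same: each is the whole $V$--stabilizer of the vertex if the vertex is full, and of an incident edge if it is thin. So $H_{k+1}=H_k$. Since $\tau^k$ is injective, $\tau(V)=V$.
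\end{proof}

\begin{prop}\label{prop:rigid}
Let $V=\gp J$ be a rigid $R$--standard subgroup with normalizer $N$. Let $\tau$ be an endomorphism of $W$ such that:
\begin{enumerate}
\item $\tau$ maps every intrinsic subgroup into a conjugate of itself;
\item $\tau(V)\leq V$, and on each proper intrinsic subgroup of $V$ the map $\tau$ is conjugation by an element of $V$;
\item $\tau^k(p)\notin N$ for all $k\geq1$ and $p\in R\setminus N$.
\end{enumerate}
Then $\tau(V)=V$.
\end{prop}

\begin{proof}
Let $\RR=g\gp I$, with $I\subseteq S$, be a residue with stabilizer $V$, and let $T$ be a principal tree which is visual for $gIg\iv$. Choose a vertex $o$ of its fundamental subtree. Define $\Pi\colon W\to T$ as the projection to $\RR$ followed by the map $vg\mapsto vo$, where $v\in V$. If a residue in $\RR$ has elliptic stabilizer, its image has diameter at most $2n$, because the corresponding generators lie in a bag. In particular $\Pi$ is $2n$--Lipschitz. We deduce that the images under $\Pi$ of the following sets have uniformly bounded diameter.
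\begin{itemize}
\item Any residue with stabilizer $U\in\HH_V$. Indeed its projection to $\RR$ is a residue with stabilizer $U\cap V$, a proper intrinsic subgroup of $V$.
\item The set of chambers adjacent to the wall of a reflection $r\notin N$. Indeed the stabilizer of the residue in Lemma~\ref{lem:proj} lies in the proper intrinsic subgroup $V\cap rVr$.
\end{itemize}
These sets are the pieces of our network.

Let $a,b\in J$ and $k\geq1$. Since $V$ is rigid, there is a sequence $a,p_1,\dots,p_h,b$ with consecutive terms linked, with $p_i\in R\setminus N$, and with $1\leq h\leq|R|$. By (1), the images of consecutive terms under $\tau^k$ lie in subgroups $U_0,\dots,U_h\in\HH_V$. Choose residues $\RR_i$ with stabilizers $U_i$. The group $U_{i-1}\cap U_i$ is $S$--parabolic and contains $\tau^k(p_i)$, so by (3) it contains a reflection $r_i\notin N$. Both $\RR_{i-1}$ and $\RR_i$ contain chambers adjacent to the wall of $r_i$. We thus have a chain of at most $2|R|+1$ overlapping pieces, and $\Pi(\RR_0)\cup\Pi(\RR_h)$ has diameter bounded independently of $k$.

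The involution $\tau^k(a)$ preserves $\Pi(\RR_0)$, and $\tau^k(b)$ preserves $\Pi(\RR_h)$. So the fixed trees of the elements of $\tau^k(J)$ are pairwise at bounded distance. By Helly's theorem some point $o_k$ is at bounded distance from all of them, and Lemma~\ref{lem:fold} applies.
\end{proof}

\section{Short isomorphisms}\label{sec:final}

Fix matrices $M$ and $M'$ as in Theorem~\ref{thm:short}. Let $\mathcal M$ be the finite set consisting of $M$ and the matrices obtainable from $M'$ by twists.

We first choose $W_0$. For a Coxeter system $(W,R)$, the geometric representation has entries in the ring generated by the numbers $2\cos(\pi/m_{st})$, which is a free $\mathbb Z$--module of finite rank. The kernel $W_R$ of reduction modulo $3$ has finite index, and is torsion-free by Minkowski's lemma. If $I\subseteq R$ and $p\in R\setminus I$, then $p\notin W_R\gp I$, since $\gp I$ preserves the coefficient of $\alpha_p$ whereas $p\alpha_p=-\alpha_p$. Compute a bound for the indices of these kernels over all matrices in $\mathcal M$, and let $W_0$ be the intersection of all normal subgroups of $W$ of index at most this bound. Then $W_0$ is torsion-free, its index $t$ is computable, and
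\begin{equation}\label{eq:sep}
p\notin W_0\gp I\quad\text{whenever $R$ has matrix in $\mathcal M$, $I\subseteq R$ and $p\in R\setminus I$.}
\end{equation}

\subsection{Markings}

Let $R$ be a matched Coxeter generating set with matrix in $\mathcal M$. We record its position relative to $S$ by a list of chambers. Reflections and residues still refer to $S$, while from now on \emph{standard} means $R$--standard.

Call a reflection \emph{relevant} if it lies in a finite standard subgroup. By (P2), a standard intrinsic subgroup $U$ is generated by its intersections with the standard maximal finite subgroups. These intersections are $S$--parabolic, so $U$ is generated by relevant reflections. A \emph{frame} for $U$, in a residue $\RR$ with stabilizer $U$, consists of one chamber of $\RR$ adjacent to the wall of $r$ for each relevant $r\in U$.

Let $V$ be standard and flexible, and choose a principal tree $T$ showing that it is matched. Let $\Delta$ be a fundamental subtree whose vertex groups are standard. The tree $T$ is also visual for a set $gIg\iv$ with $I\subseteq S$. So its vertices and edges may be identified, $V$--equivariantly, with residues inside $g\gp I$, in such a way that each edge is contained in its two endpoints.

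\begin{defn}
A \emph{marking} of $R$ is a list of chambers made up as follows.
\begin{itemize}
\item[(M1)] For each standard intrinsic subgroup $U$, a frame for $U$ in some residue.
\item[(M2)] For each such $U$ with $U/F(U)$ irreducible affine, a further chamber $x_U$ such that each chamber of this frame lies in a finite residue together with $x_U$.
\item[(M3)] For each standard flexible subgroup, and some $T$ and $\Delta$ as above: a frame for $\stab(v)$ in each vertex $v$ of $\Delta$, and a chamber in each edge of $\Delta$.
\end{itemize}
\end{defn}

Markings exist; only (M2) needs comment. A residue with stabilizer $U$ is the product of a finite residue with the set of alcoves of $U/F(U)$. By (P5), the non-trivial images of $R\cap U$ in $U/F(U)$ are the reflections in the faces of an alcove. Let $x_U$ be a chamber over this alcove. Each finite standard subgroup of $U$ stabilizes a finite subresidue containing $x_U$, and we choose the frame in these subresidues.

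The length of a marking is at most a number $m$ computable from $M$ and $M'$. Repeating chambers if necessary, we write it as $x_1,\dots,x_m$. Let $C_0$ be the corresponding constant from Theorem~\ref{thm:shorten}.

\begin{prop}\label{prop:step}
If a marking of $R$ has diameter at least $C_0$, then there is an automorphism $\tau$ of $W$ such that $\tau(R)$ is matched and has a marking with a smaller value of $\sum_{i,j}\dist(x_i,x_j)$.
\end{prop}

\begin{proof}
Let $Q$ and $q_1,\dots,q_m$ be given by Theorem~\ref{thm:shorten}. We refer to its conclusions as (1), (2) and (3).

\medskip
\noindent\textbf{Step 1.} \emph{Definition of $\tau$.}
For a relevant reflection $r$ put $r^*=q_irq_i\iv$, where $x_i$ is adjacent to the wall of $r$. By (2) this does not depend on $i$. By (1) the $q_i$ are constant on the frame of each standard maximal finite subgroup, so on its reflections $r\mapsto r^*$ is a conjugation. Two of these conjugations agree on the intersection of their domains, which is generated by reflections. Each generator in $R$, and each defining relation, lies in a standard maximal finite subgroup. So we obtain an endomorphism $\tau$ of $W$ with $\tau(r)=r^*$. It conjugates each element of $R$ by one of the $q_i$; in particular it is the identity modulo $W_0$.

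Suppose that a residue $\RR$ carries one of our frames, for a subgroup $U$. By (1), either the $q_i$ with $x_i\in\RR$ are all equal, or $Q\leq U$. In the first case $\tau|_U$ is conjugation by their common value, and in the second $\tau(U)\leq U$. In both cases the residue $\RR^*=q_i\RR$ is the same for all $x_i\in\RR$, and
\begin{equation}\label{eq:star}
\tau(U)\leq\stab(\RR^*).
\end{equation}
Thus $\tau$ maps every intrinsic subgroup into a conjugate of itself.

Now let $V$, $T$ and $\Delta$ be as in (M3), and suppose that $Q\leq V$. If $x_i$ is the chamber marked in an edge $e=[u,v]$ of $\Delta$, then $q_ie$ is an edge of $T$ joining $u^*$ to $v^*$. So \emph{the vertices $v^*$ span a fundamental subtree $\Delta^*$ of $T$.}

\medskip
\noindent\textbf{Step 2.} \emph{The map $\tau$ is an automorphism.}
Call a subgroup \emph{intact} if on it $\tau$ is conjugation by one of the $q_i$. If $W$ is intact there is nothing to prove. Otherwise let $V=\gp J$ be a minimal standard intrinsic subgroup which is not intact. By Step 1 we have $Q\leq V$ and $\tau(V)\leq V$. By minimality and (P1), on each proper intrinsic subgroup of $V$ the map $\tau$ is conjugation by an element of $V$.

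It is enough to prove that $\tau(V)=V$. For then $\tau(W)$ contains all the $q_i$, hence contains $R$, and $W$ is Hopfian.

We claim that $V$ splits. Suppose not. By Lemma~\ref{lem:nosplit}, any two elements of $J$ lie in an intact subgroup. If the $q_i$ take only two values $q,q'$, there are $a,b\in J$ with $\tau(a)\neq qaq\iv$ and $\tau(b)\neq q'bq'^{-1}$, which is impossible. So $Q$ is affine.

Suppose that some $p\in J$ does not normalize $Q$. A non-trivial element of $Q\cap W_0$ has parabolic closure $Q$, so it does not commute with $p$. Hence only one value $q$ of the $q_i$ satisfies $\tau(p)=qpq\iv$. Each $s\in J$ lies in an intact subgroup together with $p$, so $\tau(s)=qsq\iv$. Then $V$ is intact, a contradiction.

Therefore $Q$ is normal in $V$. By (P3) it is a component of the $S$--parabolic subgroup $V$. By (P4) the subgroup $U=QF(V)$ is intrinsic and standard, and the elements of $J\setminus U$ commute with $Q$. By (M2) and (1), $U$ is intact. The elements of $J\setminus U$ are fixed by $\tau$ and by conjugation by any $q_i$. So $V$ is intact, and this contradiction proves the claim.

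If $V$ is flexible, let $v$ be a vertex of $\Delta$. The group $\tau(\stab(v))$ is a conjugate of $\stab(v)$, so by \eqref{eq:star} it equals $\stab(v^*)$. The vertex groups of $\Delta^*$ generate $V$, whence $\tau(V)=V$.

If $V$ is rigid, then $\tau(V)=V$ by Proposition~\ref{prop:rigid}. Its third hypothesis follows from \eqref{eq:sep}, since the normalizer of $V$ is standard and $\tau$ is the identity modulo $W_0$.

\medskip
\noindent\textbf{Step 3.} \emph{The new marking.}
The automorphism $\tau$ permutes the finitely many conjugacy classes of intrinsic subgroups, and by \eqref{eq:star} it does not raise the $S$--rank of any of them. So it preserves these ranks, and equality holds in \eqref{eq:star}. The relevant reflections for $\tau(R)$ are the reflections $r^*$. Hence replacing each $x_i$ by $q_ix_i$ turns a frame for $U$ in $\RR$ into a frame for $\tau(U)$ in $\RR^*$. Condition (M2) persists, since by (1) all the chambers involved in it are moved by the same element.

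Let $V$, $T$ and $\Delta$ be as in (M3). If $Q\not\leq V$, then by (1) all chambers marked in the vertices and edges of $\Delta$ are moved by the same $q$, and $\tau|_V$ is conjugation by $q$. We then translate $T$ and $\Delta$ by $q$. If $Q\leq V$, then the vertex groups of $\Delta^*$ are $\tau(R)$--standard, and we use $T$ and $\Delta^*$. So $\tau(R)$ is matched and $(q_ix_i)$ is a marking of it. By (3) the sum of distances has decreased.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:short}]
By Proposition~\ref{prop:match} we may assume, after twists, that $R$ is matched. Applying Proposition~\ref{prop:step} finitely many times, and then an inner automorphism, we obtain a marking with $x_1=1$ and diameter less than $C_0$. Each $s\in R$ lies in a standard maximal finite subgroup, so it stabilizes a finite residue containing some $x_i$. Hence its length is at most $2C_0+\ell_0$, where $\ell_0$ bounds the diameters of the finite residues.
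\end{proof}

\subsection{The algorithm}

We use the fact that one can decide whether a given finite set of reflections generates $W$. Indeed, Dyer's procedure \cite{Dy} computes the canonical generators of a finitely generated reflection subgroup, and the subgroup is $W$ exactly when these are the elements of $S$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider the following test for an ordered pair $(M,M')$. List the matrices $M''$ obtainable from $M'$ by twists. For each of them, use the solution of the word problem to list the homomorphisms $W(M'')\to W(M)$ sending every generator to an element of length at most $C(M,M')$. For each homomorphism, collect the reflections of $W(M)$ lying in images of finite standard subgroups. The test succeeds if one of these finite collections generates $W(M)$.

If the test succeeds, then $W(M')$ surjects onto $W(M)$. If the groups are isomorphic, then by Theorem~\ref{thm:short} the list contains an isomorphism. The images of the standard maximal finite subgroups under it are parabolic and generate $W(M)$, so the test succeeds.

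Now run the test for both $(M,M')$ and $(M',M)$. If the groups are isomorphic, both runs succeed. If both succeed, each group is a quotient of the other, and since the groups are Hopfian they are isomorphic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:list}]
Let $f$ be the largest order of a finite subgroup of $W(M)$, and let $R$ be any Coxeter generating set. The finite entries of its matrix are at most $f$. Distinct $R$--standard maximal finite subgroups are not conjugate, since each fixes a single point of the Davis complex and this point lies in the fundamental chamber. So there are at most $2^n$ of them, and $|R|\leq2^nf$. Apply Theorem~\ref{thm:main} to the finitely many matrices within these bounds.
\end{proof}

\begin{thebibliography}{BMMN02}

\bibitem[AB08]{AB} P.~Abramenko and K.~S. Brown, \emph{Buildings: theory and applications}, Springer, New York, 2008.

\bibitem[BD14]{BD} J.~Behrstock and C.~Dru\c{t}u, \emph{Divergence, thick groups, and short conjugators}, Illinois J. Math. \textbf{58} (2014); \textsc{arXiv:1110.5005}.

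\bibitem[BF91]{BF} M.~Bestvina and M.~Feighn, \emph{Bounding the complexity of simplicial group actions on trees}, Invent. Math. \textbf{103} (1991).

\bibitem[BH93]{BH} B.~Brink and R.~Howlett, \emph{A finiteness property and an automatic structure for Coxeter groups}, Math. Ann. \textbf{296} (1993).

\bibitem[BMMN02]{BMMN} N.~Brady, J.~McCammond, B.~M\"uhlherr, and W.~Neumann, \emph{Rigidity of Coxeter groups and Artin groups}, Geom. Dedicata \textbf{94} (2002).

\bibitem[CCT26]{CCT} C.~Cashen, M.~Chu, and J.~Tao, \emph{Hyperbolic models and stability recognition for Coxeter groups}, preprint \textsc{arXiv:2608.17036}, 2026.

\bibitem[CD00]{CD} R.~Charney and M.~Davis, \emph{When is a Coxeter system determined by its Coxeter group?}, J. London Math. Soc. (2) \textbf{61} (2000).

\bibitem[CM13]{CM} P.-E. Caprace and T.~Marquis, \emph{Open subgroups of locally compact Kac--Moody groups}, Math. Z. \textbf{274} (2013).

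\bibitem[CP10]{CP} P.-E. Caprace and P.~Przytycki, \emph{Twist-rigid Coxeter groups}, Geom. Topol. \textbf{14} (2010).

\bibitem[Dav08]{Da} M.~Davis, \emph{The geometry and topology of Coxeter groups}, Princeton Univ. Press, 2008.

\bibitem[Deo82]{De} V.~Deodhar, \emph{On the root system of a Coxeter group}, Comm. Algebra \textbf{10} (1982).

\bibitem[DG11]{DG} F.~Dahmani and V.~Guirardel, \emph{The isomorphism problem for all hyperbolic groups}, Geom. Funct. Anal. \textbf{21} (2011).

\bibitem[Dye90]{Dy} M.~Dyer, \emph{Reflection subgroups of Coxeter systems}, J. Algebra \textbf{135} (1990).

\bibitem[Fu13]{Fu} X.~Fu, \emph{Coxeter groups, imaginary cones and dominance}, Pacific J. Math. \textbf{262} (2013).

\bibitem[GL07]{GL} V.~Guirardel and G.~Levitt, \emph{Deformation spaces of trees}, Groups Geom. Dyn. \textbf{1} (2007).

\bibitem[HP18]{HP} J.~Huang and P.~Przytycki, \emph{A step towards Twist Conjecture}, Doc. Math. \textbf{23} (2018).

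\bibitem[Mih07]{Mi} M.~Mihalik, \emph{The even isomorphism theorem for Coxeter groups}, Trans. Amer. Math. Soc. \textbf{359} (2007).

\bibitem[MM08]{MM} T.~Marquis and B.~M\"uhlherr, \emph{Angle-deformations in Coxeter groups}, Algebr. Geom. Topol. \textbf{8} (2008).

\bibitem[MRT07]{MRT} M.~Mihalik, J.~Ratcliffe, and S.~Tschantz, \emph{Matching theorems for systems of a finitely generated Coxeter group}, Algebr. Geom. Topol. \textbf{7} (2007).

\bibitem[MT09]{MT} M.~Mihalik and S.~Tschantz, \emph{Visual decompositions of Coxeter groups}, Groups Geom. Dyn. \textbf{3} (2009).

\bibitem[M\"uh06]{Mu} B.~M\"uhlherr, \emph{The isomorphism problem for Coxeter groups}, The Coxeter Legacy, Amer. Math. Soc., Providence, 2006.

\bibitem[MW02]{MW} B.~M\"uhlherr and R.~Weidmann, \emph{Rigidity of skew-angled Coxeter groups}, Adv. Geom. \textbf{2} (2002).

\bibitem[Par07]{Pa} L.~Paris, \emph{Irreducible Coxeter groups}, Internat. J. Algebra Comput. \textbf{17} (2007).

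\bibitem[RS94]{RS} E.~Rips and Z.~Sela, \emph{Structure and rigidity in hyperbolic groups I}, Geom. Funct. Anal. \textbf{4} (1994).

\bibitem[RT08]{RT} J.~Ratcliffe and S.~Tschantz, \emph{Chordal Coxeter groups}, Geom. Dedicata \textbf{136} (2008).

\end{thebibliography}
\end{document}
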